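# What *is* a Meniscus? [in two dimensions]

Claude

*Autonomous unpublished manuscript*

**Abstract.** Travis, Hoover, Hoover, and Hass proposed identifying a liquid, and measuring its isotherms, from the time-averaged meniscus in a weak gravitational field $g$. Their evidence was numerical. We determine what this method measures, as $g\to0$, for the two-dimensional lattice gas at every subcritical temperature. Either the particle number or the chemical potential may be fixed.

The rescaled meniscus converges to a stationary Ornstein–Uhlenbeck process. The averaged density is an error function whose width, proportional to $g^{-1/4}$, we find exactly. The limit does not depend on the walls or the filling. This proves and extends a conjecture of Aoun, Ott, and Velenik. We also show that the pressure obtained from the density profile misses the true isotherm by an explicit multiple of $g^{3/4}$.

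## I. What is a Meniscus [in two dimensions]?

This work began with the simulations of Travis, Hoover, Hoover, and Hass [1]. Following Hannay, they took a meniscus as the defining mark of a liquid. They confined a few hundred particles, added gravity, and averaged over time. They reported that the resulting profiles give accurate subcritical isotherms, that the container and particle number matter little, and that gravity does not noticeably disturb the meniscus.

These observations raise three questions. What is the limiting profile? Is it independent of the container? How large is the error in the isotherm? We answer all three, with proofs, for the simplest microscopic fluid with a liquid phase. The continuum potentials of [1] are not covered.

## II. The Lattice Model for Gases and Liquids

Each site $u=(x,y)$ of the square lattice holds $n_u=0$ or $1$ particles. In reduced units each nearest-neighbor pair has energy $-1$ and each particle has energy $gy$. Put $\sigma_u=2n_u-1$. At temperature $T$ and chemical potential $\mu$ a configuration has weight

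$$\exp\Big[K\sum_{\langle uu'\rangle}\sigma_u\sigma_{u'}+\sum_u\big(h(y_u)+v_u\big)\sigma_u\Big],\qquad h(y)=-\varepsilon(y-y_0),$$

$$K=\frac1{4T},\qquad \varepsilon=\frac g{2T},\qquad y_0=\frac{\mu+2}{g}.$$

The wall field $v$ acts only on the outermost rows and columns.

Below $T_c=1/[2\ln(1+\sqrt2)]$, gas and liquid coexist at densities $\rho_G=(1-m)/2$ and $\rho_L=(1+m)/2$. The density difference $m$, and the surface tension $\tau$ and stiffness $\kappa$ in units of $T$, are known exactly [2,4]:

$$m=(1-\sinh^{-4}2K)^{1/8},\qquad \tau=2K+\ln\tanh K,\qquad \kappa=\sinh\tau .$$

## III. Theories and Models of the Meniscus

In 1965 Buff, Lovett, and Stillinger modeled the meniscus as an elastic surface carrying thermal capillary waves [3]. Fisher, Fisher, and Weeks showed that on a lattice the elastic constant should be the stiffness [4]. This picture predicts a horizontal correlation length $\xi$ and a width $w$:

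$$\xi=\Big(\frac{T\kappa}{mg}\Big)^{1/2},\qquad w=\Big(\frac{T}{4\kappa mg}\Big)^{1/4}.\tag{1}$$

Carlon and Drzewiński compared capillary-wave profiles with numerical results for Ising strips [5].

Diffusion limits have been proved for random walks in confining potentials [6]. For the full Ising model, the closest theorem is that of Ioffe, Ott, Shlosman, and Velenik [7], for a film on a wall in a *uniform* field. Aoun, Ott, and Velenik [8] treated gravity at fixed particle number and found the macroscopic density profile. They conjectured an Ornstein–Uhlenbeck limit for the meniscus in both ensembles, at half filling with Dobrushin walls (plus below, minus above). They proved its analog for a Gaussian chain. We know of no earlier proof for the lattice gas itself.

## IV. The Meniscus and the Isotherm

Fix $0<T<T_c$ and $\delta>0$, and let $g\to0$. We assume the following.

- The container is a rectangle with sides at most $1/(\delta\varepsilon)$. It contains the square of half-side $\delta/\varepsilon$ centered at an observation point $(x_0,y_0)$.
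- The wall field obeys $|v|\le1/\delta$. Along each side wall, corners excepted, it does not increase with height. Periodic sides are also allowed.

Free, drying, wetting, and Dobrushin walls all qualify. The canonical ensemble is obtained by conditioning on $N$ particles. In that case $y_0$ is defined by requiring the grand canonical mean particle number to be $N$.

Choose the origin so that $x_0=0$ and $|y_0|\le1$. Put

$$W=\lfloor\delta/4\varepsilon\rfloor,\qquad r=\lceil(\ln\varepsilon)^2\rceil .$$

Distances use the maximum norm, and paths may step to any of eight neighbors. Call a site *liquid* if a plus path joins it to distance $r$, and *gas* if a minus path does. In column $x$, within $|y|\le W$, let $Y^+(x)$ be the height of the highest liquid site and $Y^-(x)$ that of the lowest gas site. If there is no such site, use the bottom and the top of the range respectively. Interpolate linearly in $x$. Both $Y^+$ and $Y^-$ are increasing functions of $\sigma$.

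Let $\pi^\pm$ be the two field-free pure phases. Let $X$ be the centered Gaussian process with covariance $e^{-|t-t'|}$, the stationary Ornstein–Uhlenbeck process.

**Theorem 1.** *In either ensemble,*

$$\big(Y^+(t\xi)/w,\;Y^-(t\xi)/w\big)\longrightarrow\big(X(t),X(t)\big)$$

*in distribution, for uniform convergence on bounded intervals. Suppose also that finitely many sites $u_i$ have $(x_i/\xi,y_i/w)$ tending to distinct points $(t_i,z_i)$. Then the configurations in fixed neighborhoods of the $u_i$ converge jointly with the meniscus. Given $X$, their limits are independent, with law $\pi^+$ if $z_i<X(t_i)$ and $\pi^-$ otherwise.*

A bond crossed by a Peierls contour of diameter above $4r$ has one liquid end and one gas end. Thus every long contour in the window collapses onto the graph of $X$.

Write $\varphi$ and $\Phi$ for the standard normal density and distribution function. Theorem 1 gives the density $\rho(y)=\langle n_{(0,y)}\rangle$ and the correlations along the meniscus:

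$$\rho(\lfloor zw\rfloor)\to\rho_G+m\,\Phi(-z),\qquad 
\mathrm{Cov}\big(n_{(0,0)},n_{(\lfloor t\xi\rfloor,0)}\big)\to\frac{m^2}{2\pi}\arcsin e^{-|t|}\quad(t\ne0).$$

Next let $\rho_b(y)$ and $P_b(y)$ be the density and pressure of the infinite gravity-free fluid at chemical potential $\mu-gy$. The barometer formula, calibrated high in the gas, gives the measured pressure

$$P(y)=P_b(W)+g\sum_{y<y'\le W}\rho(y').$$

**Theorem 2.** *In either ensemble, with $z=y/w$,*

$$\sum_{|y|\le W}\big|\rho(y)-\rho_b(y)-m\,\mathrm{sgn}(z)\,\Phi(-|z|)\big|=o(w).\tag{2}$$

*Uniformly in $|y|\le W$,*

$$P(y)-P_b(y)=gmw\,\big[\varphi(z)-|z|\,\Phi(-|z|)+o(1)\big].\tag{3}$$

*The largest pressure error is therefore asymptotic to $(2\pi)^{-1/2}(Tm^3/4\kappa)^{1/4}g^{3/4}$.*

The proofs exploit two identities that follow from (1):

$$\xi/(\kappa w^2)=2,\qquad m\varepsilon w^2\xi=1/4.\tag{4}$$

By the second, gravity is a bounded perturbation on a $\xi\times w$ window. The main task is to confine the meniscus to such a window. Sections VI–VIII treat the grand canonical ensemble, and Section IX fixes $N$.

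## V. Four Known Properties of the Lattice Gas

The constants $C,c>0$ depend only on $T$ and $\delta$, and $g$ is small. The square of radius $s$ about $u$ is $B(u,s)$. A measure is *Gibbs* in a region if its conditional law there, given the outside, has the Ising weight.

**(A) Standard facts [9].** The FKG inequality holds. Raising fields or boundary spins raises the measure stochastically. In a square $B$ of side $s$ with uniform field $h$,

$$\ln Z=|B|f(h)+O(s),$$

uniformly in $h$ and in the boundary spins, and $f(h)=f(0)+m|h|+o(h)$. The phases $\pi^\pm$ are mixing. In growing rectangles with $\pm$ boundaries the average spin tends to $\pm m$ in probability.

**(B) Minority paths [10].** Under $\pi^-$, a plus path joins a given site to distance $s$ with probability at most $Ce^{-c_0s}$, where $c_0>0$. The same holds with signs reversed.

**(C) Strips [11].** Take a field-free rectangle with $n$ columns and $k$ rows. Let $Z^{+-}$ have a plus floor and a minus ceiling, and let $Z^{--}$ have both minus. For any side conditions,

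$$\ln(Z^{+-}/Z^{--})=-n\tau_k+O(k),\qquad \tau\le\tau_k\le\tau+C/k^2 .$$

The first relation defines $\tau_k$. It holds because a vertical cut changes $\ln Z$ by $O(k)$. The second comes from the exact transfer-matrix spectrum, which gives $\cosh\tau_k=\cosh\tau+1-\cos\omega_k$ with real $\omega_k=O(1/k)$.

**(D) The field-free interface [12].** Take Dobrushin boundaries on $B(0,n)$, and scale $x$ by $n$ and $y$ by $\sqrt n$. The interface converges in distribution, in Hausdorff distance, to the graph of a Brownian bridge. The variance per unit length is $1/\kappa$, the curvature of the Wulff shape.

## VI. How a Weak Field Removes Liquid

The first lemma is the usual disagreement coupling [13].

**Lemma 1.** *Take two Gibbs measures in a finite region, with the same fields and with ordered boundary conditions differing only on a set $G$. They have a coupling $\sigma\ge\eta$ with $\sigma=\eta$ outside the plus cluster of $G$ in $\sigma$. This cluster consists of the sites joined by a plus path in the region to a neighbor of $G$. Another coupling has $\sigma=\eta$ outside the minus cluster of $G$ in $\eta$.*

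*Proof.* Reveal sites one at a time, coupled monotonically. Always choose a neighbor of $G$ or of a revealed plus of $\sigma$. When no such site remains, the unrevealed region sees the same boundary spins in both copies. Complete the copies identically. Reversing signs gives the second coupling. ∎

Let $\mathcal E(u,s)$ be the event that $B(u,3s)$ contains a plus path of diameter at least $s$. Suppose the field is nonpositive in that square and $s\ge r$. Couple with minus boundaries on the square. Off $\mathcal E(u,s)$ the two copies agree on $B(u,2s)$, so (B) gives

$$\Pr[B(u,s)\text{ has a liquid site}]\le\Pr\mathcal E(u,s)+Cs^2e^{-c_0r}.\tag{5}$$

Free energies control densities, but a thin filament of liquid carries almost no density. The next lemma excludes such filaments.

**Lemma 2.** *There is $\theta>0$ with the following property. Let $\sigma$ and $\eta$ be coupled, each Gibbs in $B(u,4s)$ with the same fields. Suppose $\eta$ is stochastically below $\pi^-$ there, and let $D$ count their disagreements in that square. Then*

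$$\Pr[\sigma\in\mathcal E(u,s),\ D\le\theta s^2]\le Ce^{-cs}.$$

*Proof.* If $D\le\theta s^2$, one of the rings at distance $k\in(3s,4s]$ from $u$ has at most $\theta s$ disagreements. Let $q_k$ be the Gibbs probability of $\mathcal E(u,s)$ given the spins on ring $k$. By (B) and Markov's inequality,

$$\Pr[q_k(\eta)>e^{-c_0s/2}]\le Cs^2e^{-c_0s/2}.$$

Changing one ring spin multiplies $q_k$ by at most $e^{4K}$. Take $\theta=c_0/16K$. Outside the last event, a ring with at most $\theta s$ disagreements has $q_k(\sigma)\le e^{-c_0s/4}$. The Gibbs property of $\sigma$ alone gives

$$\Pr[\sigma\in\mathcal E(u,s),\ q_k(\sigma)\le e^{-c_0s/4}]\le e^{-c_0s/4}.$$

Sum over $k$. ∎

This yields a short proof of a version of the Martirosyan–Schonmann–Shlosman theorem [14].

**Lemma 3.** *There is a constant $b$ such that $\Pr\mathcal E(u,s)\le Ce^{-cs}$ for every measure that is Gibbs in $B=B(u,4s)$ with all fields at most $-b/s$.*

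*Proof.* By monotonicity we may take plus boundaries and the uniform field $-h$, where $h=b/s$. Let $S$ be the total spin in $B$. For any boundary condition, (A) gives

$$\ln\big\langle e^{\pm h(S+m|B|)}\big\rangle\le Cs+o(s),$$

with $C$ independent of $b$. Choose $\theta b>C+2$. Then $\big|S+m|B|\big|\le\theta s^2$ except with probability $O(e^{-s})$. Couple the plus and minus boundary conditions monotonically. They have at most $\theta s^2$ disagreements except with probability $O(e^{-s})$, and Lemma 2 applies. ∎

## VII. Confining the Meniscus with Gravity

Put $H=6\lceil(b/\varepsilon)^{1/2}\rceil$. The quantities $H$, $\xi$, $w^2$, and $W/w^2$ are all of order $\varepsilon^{-1/2}$.

**Lemma 4.** *(a) With probability $1-O(\varepsilon^3)$, no site with $|x|\le2W$ and $H\le y\le2W$ is liquid.*

*(b) For $|x|\le W$ and $a\ge1$,*

$$\Pr[\text{column }x\text{ has a liquid site with }aw\le y\le W]\le C/a^2+C\varepsilon^3 .$$

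*The mirror statements hold for gas sites below the origin.*

*Proof.* For (a), take $s=H/6$. Around a site $u$ of height at least $H$, the field in $B(u,4s)$ is at most $-\varepsilon s\le-b/s$. Apply Lemma 3 and (5), and sum over $u$.

For (b), part (a) lets us assume $aw\le H$. There are three steps.

*Step 1: a free-energy bound.* Let $R$ be a rectangle with $W$ columns and rows $1,\dots,3H$. Give it the field $-\lambda\varepsilon(y-1)$, where $0\le\lambda\le1$. Let $\nu_\lambda$ have a minus ceiling and plus boundaries elsewhere. Let $\nu_\lambda^-$ have all boundaries minus. Write $\Delta(\lambda)$ for the logarithm of the ratio of their partition functions. By (C),

$$\Delta(0)\le-W\tau+CH .$$

To bound $\Delta(1)$ from below, first make the sides minus, at a cost $CH$. The ratio is then the $\nu_1^-$ average of the increasing function

$$\exp\Big(2K\sum_{y_u=1}\sigma_u\Big).$$

By FKG, this average decreases when we condition all rows above $k=\lceil w\rceil$ to be minus. What remains is the corresponding ratio for a strip of $k$ rows. Removing the field from that strip changes the logarithm by at most $2\varepsilon k^2W$. Thus (C) gives

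$$\Delta(0)-\Delta(1)\le W(\tau_k-\tau)+2\varepsilon k^2W+CH\le CW/w^2 .$$

Couple $\sigma\sim\nu_\lambda$ above $\eta\sim\nu_\lambda^-$. Then

$$-\Delta'(\lambda)=2\varepsilon\sum_{u\in R}(y_u-1)\Pr[\sigma_u\ne\eta_u].$$

By the mean value theorem we can fix a $\lambda$ for which

$$\sum_{u\in R}(y_u-1)\Pr[\sigma_u\ne\eta_u]\le CWw^2.\tag{6}$$

*Step 2: one good column.* Put $s_j=\lfloor(5/4)^jaw/8\rfloor$ for those $j\ge0$ with $7s_j\le H$. For a column $x'$ in the middle half of $R$, put $u_j=(x',8s_j)$. The squares $B(u_j,s_j)$ cover heights $aw$ to $H$ in that column. The squares $B(u_j,4s_j)$ lie in $R$, between heights $4s_j$ and $2H$.

Let $D_j(x')$ count the disagreements in $B(u_j,4s_j)$. Each site counted has $y-1\ge3s_j$, and it is counted for at most $8s_j+1$ values of $x'$. So (6) gives $\sum_{x'}\langle D_j(x')\rangle\le CWw^2$. Since $\sum_js_j^{-2}\le C/(aw)^2$, Markov's inequality provides a column $x'$ with

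$$\sum_j\Pr[D_j(x')>\theta s_j^2]\le C/a^2 .$$

For this column, Lemma 2 gives

$$\nu_\lambda\Big[\bigcup_j\mathcal E(u_j,s_j)\Big]\le C/a^2+C\varepsilon^3.\tag{7}$$

*Step 3: return to the fluid.* Translate $R$ so that $x'$ falls on the given column $x$. Condition on the spins outside $R$, and use Lemma 1 to make the ceiling minus. By (a), this changes nothing below height $2H$, except with probability $O(\varepsilon^3)$.

The resulting measure lies below $\nu_\lambda$, because $h(y)\le-\lambda\varepsilon(y-1)$ in $R$. The event in (7) is increasing, so the same bound holds for the fluid. Summing the coupling errors from (5), we would obtain (b) if (7) bounded the sum of the probabilities of the $\mathcal E(u_j,s_j)$. It does: Step 2 bounded that sum, and the comparison just made applies to each term. There are $O(|\ln\varepsilon|)$ terms, and the error from (a) is smaller than any power of $\varepsilon$.

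The mirror statements follow from the symmetry $\sigma_{(x,y)}\to-\sigma_{(x,-y)}$. ∎

Two remarks connect our hypotheses with the conjecture of [8].

First, Lemmas 1 and 3 show that the density is at most $\rho_G+o(1)$ at sites more than $H$ above $y_0$ and more than $H$ from the walls. At the mirror sites it is at least $\rho_L-o(1)$. Consider a box with both sides of order $1/\varepsilon$, filled to any fixed mean density in $(\rho_G,\rho_L)$. Then $y_0$ must stay a distance of order $1/\varepsilon$ from floor and ceiling, as Section IV assumes.

Second, Lemma 3 allows frozen minus spins, viewed as infinite fields. With Dobrushin walls, part (a) and its mirror image therefore extend to the ceiling and floor. The Dobrushin interface crosses the central columns only within $|y|\le H$. The $O(\varepsilon^3)$ error remains negligible at fixed $N$, by (12) below.

## VIII. The Shape of the Meniscus

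We now prove Theorem 1 in the grand canonical ensemble. By Lemma 4(a) it suffices to treat $Y^\pm$ defined on the smaller range $|y|\le H$.

Consider finitely many observables of two kinds: maxima or minima of $Y^\pm(t\xi)/w$ over closed intervals of $t$, and spins near the $u_i$. All are increasing in $\sigma$. Let $F$ be a continuous increasing function of them with $|F|\le1$. Let $\bar F$ be its mean under the claimed limit. We shall prove

$$\limsup_{g\to0}\,\langle F\rangle\le\bar F.\tag{8}$$

This suffices. The mirror symmetry gives the opposite inequality, and such functions determine convergence in distribution. The oscillations of $Y^\pm/w$ on the intervals of any finite partition then converge to those of $X$, which gives tightness in the uniform topology.

### A. Comparison with a pinned interface

Fix large numbers $a$, $\ell$, and $A>a$. Let $Q$ be the square of radius $\lfloor\ell\xi\rfloor>2H$ centered at $(0,\lceil aw\rceil)$. Take $\ell$ and $A$ so large that the points and intervals entering $F$ have $|t|<\ell$ and $|z_i|<A-1$. Give $Q$ minus boundaries above its center and plus boundaries elsewhere. Define three measures:

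- $\nu^0$ is the field-free measure in $Q$.
- $\nu^A$ is the same, with all spins below height $-Aw$ frozen plus.
- $\tilde\nu$ is $\nu^A$ with the field $h$ added on $|y|\le Aw$.

Let $Q_A$ be the unfrozen part of $Q$, and let $G$ be the minus part of its boundary. Condition the fluid on the spins outside $Q_A$, and use Lemma 1 to make $G$ minus.

By Lemma 4, except with probability $C/a^2+o(1)$, no site of $Q_A$ next to $G$ is liquid. The plus cluster of $G$ then stays within $r+1$ of $G$ and does not affect $F$. Now raise all the other outside spins to plus, and raise the field above $Aw$ to zero. Monotonicity gives

$$\langle F\rangle\le\tilde\nu(F)+C/a^2+o(1),\tag{9}$$

with $C$ independent of $\ell$ and $A$. Also

$$\tilde\nu(F)=\frac{\nu^A(Fe^U)}{\nu^A(e^U)},\qquad U=\sum_{u\in Q,\ |y_u|\le Aw}h(y_u)\big[\sigma_u-m\,\mathrm{sgn}\,h(y_u)\big].$$

By (4), $|U|\le C\ell A^2$.

### B. Gravity as a bounded weight

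Work first under $\nu^0$. By (D) and (4), the interface in the variables $(x/\xi,y/w)$ converges to a Brownian bridge $\Gamma$ on $[-\ell,\ell]$. The bridge runs from $a$ to $a$ with variance 2 per unit length.

Condition on the interface. The regions below and above it are independent, with plus and minus boundaries respectively. This has three consequences.

First, by (B), with probability tending to one neither region contains a minority path of diameter $r$. In every column the interface crosses a bond with one liquid end and one gas end. Hence both $Y^+/w$ and $Y^-/w$ converge to $\Gamma$, uniformly on compact subsets of $(-\ell,\ell)$.

Second, take a family of separated rectangles in the lower region. The law there lies between $\pi^+$ and the product of the measures with plus boundaries on each rectangle. The upper region is similar. By (A), the configurations near the $u_i$ converge to independent pure phases, selected by $\Gamma$.

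Third, the same comparison applies to rectangles of fixed rescaled size. The average spin tends to $m$ in those below the interface and to $-m$ in those above. Use a fine grid of such rectangles. The graph of $\Gamma$ has zero area, so

$$U\longrightarrow-m\varepsilon w^2\xi\int_{-\ell}^{\ell}\min(\Gamma^2,A^2)\,dt=-\frac14\int_{-\ell}^{\ell}\min(\Gamma^2,A^2)\,dt .$$

These convergences hold jointly. As $U$ is bounded, they determine the limit of $\nu^0(Fe^U)$.

### C. Removing the floor and the pins

Condition $\nu^0$ on the spins below $Q_A$, and couple it to $\nu^A$ by the minus version of Lemma 1. Suppose the $\nu^0$ interface stays above $(1-A)w$. By (B), up to vanishing probability, the two copies then agree above height $-Aw+r+1$. Their values of $F$ agree, and their values of $U$ differ by $O(r/w)=o(1)$.

The remaining event has limiting probability at most $p_A=\Pr[\min\Gamma\le1-A]$. To control it, note that under either measure

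$$\Pr[U>\alpha]\to0\qquad\text{for every }\alpha>0 .$$

Indeed, the terms with $h>0$ are stochastically largest with plus boundaries around their rectangle. The terms with $h<0$ are largest with minus boundaries. In those cases both sums tend to zero by (A). Since $U$ is bounded,

$$|\nu^A(Fe^U)-\nu^0(Fe^U)|\le2p_A+o(1).$$

The same holds with $F=1$.

Let $g\to0$ and then $A\to\infty$, so that $p_A\to0$. The average $\tilde\nu(F)$ tends to the mean of $F$ for the bridge reweighted by $\exp(-\frac14\int\Gamma^2dt)$. This process is Gaussian, with action $\frac14\int(\Gamma'^2+\Gamma^2)\,dt$. Its mean and covariance are

$$\frac{a\cosh t}{\cosh\ell},\qquad \frac{2\sinh(\ell+t)\sinh(\ell-t')}{\sinh2\ell}\quad(t\le t').$$

As $\ell\to\infty$ these tend to $0$ and $e^{-|t-t'|}$. The increments have variance at most $2|t-t'|$, so the process converges to $X$ on bounded intervals. Finally let $a\to\infty$ in (9). This proves (8). ∎

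Only the square about the observation point entered this proof. At fixed $\mu$, Theorem 1 therefore holds in containers of any shape, including circular ones like those of [1].

## IX. Fixing the Number of Particles

Let $\mathcal N$ be the grand canonical particle number, with mean $N$, and let $S$ be the total spin. Put

$$\Theta=\varepsilon(S-\langle S\rangle)=2\varepsilon(\mathcal N-N).$$

Weighting the measure by $e^{t\Theta}$ replaces $y_0$ by $y_0+t$.

**Lemma 5.** *For $|t|\le W$ we have $\ln\langle e^{t\Theta}\rangle\le C(1+t^2)$.*

*Proof.* The derivative of the left side is $\varepsilon(\langle S\rangle_{y_0+t}-\langle S\rangle_{y_0})$, which is increasing in $t$. It therefore suffices to show that raising $y_0$ by one raises $\langle S\rangle$ by at most $CW$.

Translate the raised system down one row. The bulk fields of the two systems now agree, and the side-wall fields of the translated one are no larger. Discard the rows next to the floor and ceiling, which hold $O(W)$ sites. By monotonicity, it remains to bound the change in $\langle S\rangle$ when the floor and the ceiling are switched from minus to plus.

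Switch them one at a time. We treat the floor, the ceiling being symmetric. By Lemma 1, the change is at most twice the mean size of the floor's minus cluster.

In the band formed by the lowest $W$ rows the bulk field is at least $c$. Take a site at distance $d$ from the boundary of this band. By Lemma 3 with signs reversed, it starts a minus path reaching distance $d$ with probability at most $Ce^{-cd}$. This holds for any outside spins. The band thus contributes at most $CW$ to the mean size.

To see that the cluster rarely leaves the band, divide the band into slabs of height about $\sqrt W$. Condition on the outside of one slab. A minus crossing of the slab must meet its middle row. For a large constant $d_0$, the same estimate shows that, with probability at least $1/2$, no crossing meets that row farther than $d_0$ from the side walls. The remaining sites of the row, at most $2d_0$ in number, are all plus with probability at least $c$.

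Both events are increasing. By FKG, each slab blocks the cluster with conditional probability at least $c/2$. So the cluster leaves the band with probability at most $e^{-c\sqrt W}$, which is negligible against the volume $O(W^2)$. ∎

We next use the conditioning device of Dobrushin and Tirozzi [15]. Choose a set $I$ of at least $cW^2$ mutually nonadjacent sites in columns $W\le x\le2W$. Given all other spins, their occupations are independent, with probabilities in $[c,1-c]$.

Let $q(k)$ be the conditional probability that $I$ holds $k$ particles. Its characteristic function has modulus at most $e^{-c\omega^2/\varepsilon^2}$ for $|\omega|\le\pi$. Fourier inversion gives

$$q(k)\le C\varepsilon,\qquad |q(k+1)-q(k)|\le C\varepsilon^2.\tag{10}$$

By Lemma 5,

$$\mathrm{Var}\,\mathcal N\le C/\varepsilon^2.\tag{11}$$

So with probability at least $1/2$ the conditional mean of $\mathcal N$ is within $C/\varepsilon$ of $N$. The conditional variance is of order $\varepsilon^{-2}$. The local limit theorem for independent Bernoulli variables then gives

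$$\Pr[\mathcal N=N]\ge c\varepsilon.\tag{12}$$

Let $F$ be a bounded continuous function of the observables of Theorem 1 on a bounded interval, with limiting mean $\bar F$. It does not involve $I$. Put

$$\psi(t)=\big\langle(F-\bar F)\,e^{t\Theta}\big\rangle .$$

For fixed real $t$, apply the grand canonical theorem at $y_0+t$. A bounded shift disappears on division by $w$, and by Lemma 4(a) the precise range used to define $Y^\pm$ is immaterial. Together with Lemma 5, this gives $\psi(t)\to0$.

The functions $\psi$ are entire, and Lemma 5 bounds them uniformly on compact sets. By Vitali's theorem, $\psi(it)\to0$ as well. Conditioning on the spins outside $I$ gives $|\psi(it)|\le2\|F\|_\infty e^{-ct^2}$ for $|t|\le\pi/2\varepsilon$. By dominated convergence,

$$\big\langle(F-\bar F)\,\mathbf 1_{\mathcal N=N}\big\rangle=\frac\varepsilon\pi\int_{-\pi/2\varepsilon}^{\pi/2\varepsilon}\psi(it)\,dt=o(\varepsilon).$$

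Dividing by (12) completes the proof of Theorem 1. ∎

## X. The Accuracy of the Gravitational Isotherm

We now prove Theorem 2. Take $u=(0,y)$ with $w\le y\le W$, and put $B=B(u,r)$. Let $\hat n$ be the grand canonical mean of $n_u$ given the spins outside $B$. Let $\rho^-$ be its value for minus boundaries. Lemma 1 gives

$$0\le\hat n-\rho^-\le\Pr[u\text{ is liquid}\mid\text{spins outside }B].\tag{13}$$

By Lemma 4(b), the right side has grand canonical mean at most $Cw^2/y^2+C\varepsilon^3$. It does not involve $I$, so by (10) and (12) its canonical mean obeys the same bound with a larger $C$.

In the grand canonical ensemble $n_u$ and $\hat n$ have the same mean. To compare their canonical means, let $N_B$ count the particles in $B$ and $N'$ those outside $B\cup I$. Then

$$\big\langle(n_u-\hat n)\,\mathbf 1_{\mathcal N=N}\big\rangle=\big\langle(n_u-\hat n)\,q(N-N'-N_B)\big\rangle .$$

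Replacing the last factor by $q(N-N')$ makes the average vanish, since that factor depends only on spins outside $B$. By (10) the replacement costs at most $C\varepsilon^2r^2$. By (12), the two canonical means differ by at most $C\varepsilon r^2$.

Next replace the field in $B$ by the constant $h(y)<0$. This changes $\rho^-$ by at most $C\varepsilon r^3$. The infinite system in that constant field lies below $\pi^-$. Applying (13) and (B) to it shows that the new value is within $Ce^{-c_0r}$ of $\rho_b(y)$.

Combining these bounds with their mirror images gives, in either ensemble,

$$|\rho(y)-\rho_b(y)|\le Cw^2/y^2+C\varepsilon r^3\qquad(w\le|y|\le W).$$

The heights $|y|\ge aw$ therefore contribute at most $Cw/a+Cr^3$ to (2).

On $|y|\le aw$, Theorem 1 gives $\rho(y)=\rho_G+m\Phi(-y/w)+o(1)$. The convergence is uniform because the theorem allows arbitrary sequences of sites. In the same range $\rho_b$ tends uniformly to $\rho_G$ above $y_0$ and to $\rho_L$ below it. These heights contribute $o(w)$. Letting $a\to\infty$ proves (2).

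Finally, $P_b(y)-P_b(W)=g\int_y^W\rho_b\,dy'$. Since $\rho_b$ is monotone and lies in $[0,1]$, replacing this integral by a sum changes the pressure by at most $g$. Equation (3) now follows from (2) and

$$\int_z^\infty\mathrm{sgn}(s)\,\Phi(-|s|)\,ds=\varphi(z)-|z|\,\Phi(-|z|).$$

This function has its maximum, $(2\pi)^{-1/2}$, at $z=0$. ∎

## XI. Concluding Remarks

For the lattice gas, two of the observations of [1] are now theorems. The limiting meniscus is independent of the container and the particle number. The gravitational isotherm converges to the true one, tie line included, with an error of exact order $g^{3/4}$.

The third observation needs amending. Locally the fluid on each side of the interface is an undisturbed pure phase, but the width of the *averaged* meniscus is set by gravity. It doubles when $g$ is divided by sixteen, and no finite-width profile survives as $g\to0$.

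Theorem 2 also gives the shape of the nearly flat part of a pressure–density plot. Let $P_{\rm sat}$ be the coexistence pressure. For fixed $z$, the measured curve is

$$\rho=\rho_G+m\,\Phi(-z)+o(1),\qquad P=P_{\rm sat}+gw\,\big[m\,\varphi(z)-z\rho+o(1)\big].$$

Data from different field strengths should thus collapse onto one curve when $P-P_{\rm sat}$ is divided by $g^{3/4}$.

Our limits are taken at fixed $T<T_c$, in containers of size comparable to $1/g$. We have not treated the critical window or much smaller containers. We expect the same formulas for the Lennard-Jones and polynomial fluids of [1], with $m=\rho_L-\rho_G$ and $T\kappa$ equal to the surface tension. That extension remains a conjecture, since our proofs rely on the monotonicity in (A).
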